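\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{subproof}[1][Subproof]{\begin{proof}[#1]}{\end{proof}}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\comp}{comp}

\title{Chv\'atal's toughness conjecture for $P_t$-free graphs\\ and $\chi$-bounded classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Chv\'atal's toughness conjecture asserts that, for some constant $\tau$, every $\tau$-tough graph on at least three vertices is Hamiltonian.
We prove the conjecture for graphs with no induced $t$-vertex path, for every $t$, and show that such graphs are even pancyclic when they are tough enough.
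The proof of Hamiltonicity works for every $\chi$-bounded class, and in particular for perfect graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph $G$ is \emph{$\tau$-tough} if $|X|\ge\tau\cdot\comp(G-X)$ for every set $X$ of vertices such that $G-X$ is disconnected, where $\comp$ counts components.
Every Hamiltonian graph is $1$-tough.
In 1973, Chv\'atal \cite{chvatal} proposed an approximate converse.

\begin{conjecture}[Chv\'atal \cite{chvatal}]\label{conj:tough}
There is a constant $\tau$ such that every $\tau$-tough graph on at least three vertices is Hamiltonian.
\end{conjecture}

Bauer, Broersma and Veldman \cite{bbv} showed that $\tau$ must be at least $9/4$.
Chv\'atal also conjectured that large toughness makes a graph $G$ \emph{pancyclic}, that is, forces cycles of all lengths from $3$ to $|G|$.
This stronger statement is false \cite{bhs,alon}.

Conjecture~\ref{conj:tough} has been verified one class at a time.
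Among perfect graphs it is known for cographs \cite{jung}, split graphs \cite{klm}, cocomparability graphs \cite{dks} and chordal graphs \cite{cjkl,kk}.
It also holds for claw-free graphs \cite{ryjacek}.
Much recent work excludes a small disjoint union of paths as an induced subgraph, such as $2P_2$ \cite{bpp,os} or $P_2\cup P_3$ \cite{shan}.
The survey \cite{bbs} covers the earlier literature.
As far as we know, the conjecture was open for $P_5$-free graphs and for perfect graphs.

Every disjoint union of paths is an induced subgraph of a path, so our first theorem covers all of these excluded graphs at once.
A graph is \emph{Hamiltonian-connected} if every two distinct vertices are the ends of a Hamilton path.

\begin{theorem}\label{thm:main}
For every integer $t\ge3$, every $200t^8$-tough $P_t$-free graph on at least three vertices is Hamiltonian-connected and pancyclic.
\end{theorem}

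This determines the $H$-free classes in which Chv\'atal's stronger conjecture survives.

\begin{theorem}\label{thm:iff}
Let $H$ be a graph. There is a constant $\tau$ such that every $\tau$-tough $H$-free graph on at least three vertices is pancyclic if and only if every component of $H$ is a path.
\end{theorem}

For Hamiltonicity we prove much more.
Let $h(G)$ be the maximum of $|F|/\alpha(F)$ over all nonempty induced subgraphs $F$ of $G$ that have no clique of size $10$.

\begin{theorem}\label{thm:general}
Every $(200h(G)+1000)$-tough graph $G$ is Hamiltonian-connected.
\end{theorem}

A hereditary class is \emph{$\chi$-bounded} if there is a nondecreasing function $f$ such that $\chi(G)\le f(\omega(G))$ for all its members.
In such a class $h(G)\le f(9)$, so \emph{Conjecture~\ref{conj:tough} holds for every $\chi$-bounded class}.
For example, every $2800$-tough perfect graph on at least three vertices is Hamiltonian.
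Other examples are graphs with no odd hole, graphs with no long hole, graphs with no induced subdivision of a fixed tree, and circle graphs (see \cite{ss}).
For graphs excluding an arbitrary forest, the bound of Bierbaumer and Buci\'c \cite{bb} and Theorem~\ref{thm:general} show that polylogarithmic toughness suffices.
We do not settle Conjecture~\ref{conj:tough} in general. For instance, Theorem~\ref{thm:general} gives nothing for triangle-free graphs.

\paragraph{Related ideas.}
Two of our steps have analogues in the proof by Huang, Zhou and Zhou \cite{hzz} of the Erd\H{o}s--Hajnal property for paths.
They induct on the length of the induced paths that a vertex can send into a set, and they purify the way in which vertices attach to a family of blocks.
We use a simple induction of this kind, which goes back to Gy\'arf\'as \cite{gyarfas}, to split a $P_t$-free graph into cliques and a part with large stable sets.
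In a loosely similar sense, we then purify the attachments of that part to the cliques, with toughness bounding the number of mixed vertices.
The quantitative machinery of \cite{hzz} is not needed.

Obtaining an Euler tour from two spanning trees is an idea of Jaeger \cite{jaeger}, used for line graphs by Zhan \cite{zhan}.
Our exchange argument adapts the alternating trees of Haxell \cite{haxell}, and its conclusion resembles the theorem of Aharoni and Berger \cite{ab} on a matroid and a complex.
The closest earlier proof is that of Kabela and Kaiser \cite{kk} for chordal graphs, which combines a hypergraph version of Hall's theorem with an Euler tour.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Graphs are finite and simple unless they are called multigraphs.
We write $|G|$ for the number of vertices of $G$, and $\alpha$, $\omega$, $\chi$ for the stability, clique and chromatic numbers.
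The path on $t$ vertices is $P_t$, and $G$ is \emph{$H$-free} if no induced subgraph of $G$ is isomorphic to $H$.
For $S\subseteq V(G)$, let $N(S)$ be the set of vertices outside $S$ that have a neighbor in $S$, and let $\chi(S)=\chi(G[S])$.
We put $[m]=\{1,\dots,m\}$, and write $B+x$ and $B-x$ for $B\cup\{x\}$ and $B\setminus\{x\}$.

\subsection{Results we use}

Apart from the theorems of Hall and Euler we need only the following result, and only for the necessity in Theorem~\ref{thm:iff}.

\begin{theorem}[Alon \cite{alon}]\label{thm:alon}
For every $\tau>0$ there is an integer $d$ such that there are $d$-regular $\tau$-tough graphs of arbitrarily large girth.
\end{theorem}

(This is Alon's eigenvalue bound on toughness, applied to the nonbipartite Ramanujan graphs of \cite{lps} of a fixed large degree.)
We also record two simple facts.

\begin{lemma}\label{lem:tough}
Let $G$ be a $\tau$-tough graph that is not complete.
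Then $|N(A)|\ge\tau|A|$ for every nonempty stable set $A$, and $G-D$ is $(\tau-|D|)$-tough for every $D\subseteq V(G)$.
\end{lemma}

\begin{proof}
If $|A|\ge2$, then every vertex of $A$ forms a component of $G-N(A)$, and the bound follows.
A vertex with a nonneighbor has degree at least $2\tau$, because deleting its neighbors disconnects $G$.
Such a vertex exists, so all degrees are at least $2\tau$, which settles the case $|A|=1$.
Finally, if $G-D-X$ has $q\ge2$ components, then $|X|\ge\tau q-|D|\ge(\tau-|D|)q$.
\end{proof}

\section{Rooted paths}\label{sec:rooted}

This section bounds $h(G)$ for $P_t$-free graphs and finds the fan that will let us adjust cycle lengths.
We use the language of \cite[Section~5]{hzz}, but our paths lie in $G$ and not in its complement.
For $u\notin Y$, a \emph{rooted $P_r$ from $u$ into $Y$} is an induced $r$-vertex path that starts at $u$ and has all its other vertices in $Y$.

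\begin{lemma}[Prefixing, {\cite[Lemma~5.1]{hzz}}]\label{lem:prefix}
Let $r\ge3$, and suppose that there is no rooted $P_r$ from $u$ into $Y$.
Let $p\in N(u)\cap Y$ and $D\subseteq Y\setminus N(u)$.
Then there is no rooted $P_{r-1}$ from $p$ into $D$.
\end{lemma}

\begin{proof}
Placing $u$ in front of such a path would give a rooted $P_r$ from $u$ into $Y$.
\end{proof}

\begin{lemma}[Gy\'arf\'as \cite{gyarfas}]\label{lem:gyarfas}
Let $t\ge3$ and $k\ge1$.
If $G$ is $P_t$-free and $\chi(N(w))\le k$ for every vertex $w$, then $\chi(G)\le(t-1)k$.
\end{lemma}

\begin{proof}
We show the following by induction on $r\ge2$: if $G[Y]$ is connected, $u\notin Y$ has a neighbor in $Y$, and there is no rooted $P_r$ from $u$ into $Y$, then $\chi(Y)\le(r-2)k$.

For $r=2$ the hypotheses are contradictory.
Let $r\ge3$, and let $D$ be the vertex set of a component of $G[Y\setminus N(u)]$.
As $G[Y]$ is connected, some $p\in N(u)\cap Y$ has a neighbor in $D$.
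By Lemma~\ref{lem:prefix} and induction, $\chi(D)\le(r-3)k$.
Another $k$ colors suffice for $N(u)\cap Y$, which completes the induction.

We may assume that $G$ is connected.
Fix a vertex $u$ and apply the statement with $r=t$ to each component of $G-u$.
This gives $\chi(G)\le(t-2)k+1\le(t-1)k$.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $t\ge3$ and let $G$ be $P_t$-free. Then
\begin{itemize}
\item[$(1)$] $h(G)\le(t-1)^8$; and
\item[$(2)$] if $G$ is $(t-1)^2$-tough and not complete, then for some vertex $w$ the graph $G[N(w)]$ contains a path on $t$ vertices, not necessarily induced.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gyarfas} and induction on the clique number, every nonempty $P_t$-free graph $F$ satisfies $\chi(F)\le(t-1)^{\omega(F)-1}$.
This gives $(1)$.

Suppose that $(2)$ fails.
In any subgraph of $G[N(w)]$, an end of a longest path has degree at most $t-2$.
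So $\chi(N(w))\le t-1$ for every $w$, and $\chi(G)\le(t-1)^2$ by Lemma~\ref{lem:gyarfas}.
A largest stable set $A$ then has $|N(A)|\ge(t-1)^2|A|\ge|G|$ by Lemma~\ref{lem:tough}, which is impossible.
\end{proof}

\section{Reducing Hamiltonicity to a linking}\label{sec:reduction}

We pack the graph with cliques and give each leftover vertex five private neighbors.
We then show that a Hamilton path exists once the cliques are joined by two suitable trees of paths.

\begin{definition}\label{def:scaffold}
A \emph{scaffold} in $G$ consists of disjoint cliques $W_1,\dots,W_m$ of size $10$, called \emph{hubs}, where $m\ge1$, and a rooted spanning forest $\Phi$ of $G$.
With $W=W_1\cup\dots\cup W_m$ and $R=V(G)\setminus W$, we require that
\begin{itemize}
\item[(S1)] in $\Phi$, every vertex of $R$ has exactly five children, and every vertex of $W$ has none; and
\item[(S2)] at most one vertex of each hub has a parent in $\Phi$.
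\end{itemize}
\end{definition}

The words parent, child, ancestor and descendant always refer to $\Phi$.

\begin{lemma}\label{lem:scaffold}
Let $G$ be $183h(G)$-tough and not complete, and let $u,v\in V(G)$.
Then $G$ has a scaffold with $u,v\in R$.
\end{lemma}

\begin{proof}
Write $h=h(G)\ge1$.
Let $W_1,\dots,W_m$ be a maximal family of disjoint cliques of size $10$ in $G-\{u,v\}$, and define $W$ and $R$ as above.
Let $S\subseteq R$ be nonempty, and let $A$ be a largest stable subset of $S$.
Since $S\setminus\{u,v\}$ contains no clique of size $10$, we have $|S|\le h|A|+2\le3h|A|$.
By Lemma~\ref{lem:tough},
\[
|N(S)|\ge|N(A)|-|S|\ge183h|A|-|S|\ge60|S|.
\]
Taking $S=R$ shows that $m\ge1$.

Call each hub and each one-element subset of $R$ a \emph{node}.
Nodes have size at most $10$, so for every $S\subseteq R$ at least $6|S|$ nodes contain a neighbor of a vertex of $S$.
By Hall's theorem we can assign to every $r\in R$ six nodes, each containing a neighbor of $r$, with no node assigned twice.
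Draw an arc from $r$ to one neighbor in each of its nodes.

Every vertex has in-degree at most one, so the directed cycles are vertex-disjoint.
For each $r\in R$ delete one arc leaving $r$, choosing the arc on a directed cycle if there is one.
The remaining digraph is acyclic and has in-degrees at most one.
It is therefore a rooted forest, and it satisfies (S1) and (S2).
\end{proof}

A \emph{link} is a path of $G$ with two distinct ends in $W$ and all its internal vertices in $R$.
A link with ends in $W_i$ and $W_j$ \emph{joins} $i$ and $j$.
A \emph{tree of links} is a set of $m-1$ links such that the pairs they join are the edges of a tree on $[m]$.

\begin{definition}\label{def:linking}
Fix a scaffold and distinct $u,v\in R$.
A \emph{linking} for $u,v$ is a pair $(\mathcal T_1,\mathcal T_2)$ of trees of links such that
\begin{itemize}
\item[(L1)] the $2m-2$ links are pairwise vertex-disjoint and contain neither $u$ nor $v$; and
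\item[(L2)] every vertex of $R$ has at least two \emph{spare} children, where a vertex is spare if it is not $u$ or $v$ and lies on none of these links.
\end{itemize}
\end{definition}

The first tree will provide connectivity, and the second will correct parities.

\begin{lemma}\label{lem:complete}
If there is a linking for $u,v$, then $G$ has a Hamilton path with ends $u$ and $v$.
\end{lemma}

\begin{proof}
We first choose a set $E_0$ of edges of $\Phi$, treating the vertices of $R$ so that parents come before children.
When $r$ is treated, we put into $E_0$ the edges from $r$ to $d(r)$ of its spare children, where
\begin{itemize}
\item $d(r)=0$ if $r$ lies on a link of $\mathcal T_1$;
\item $d(r)=1$ if $r$ lies on a link of $\mathcal T_2$, or $r\in\{u,v\}$, or the edge from $r$ to its parent is already in $E_0$; and
\item $d(r)=2$ otherwise.
\end{itemize}
This is possible by (L2).
Note that the edge from a vertex to its parent can be in $E_0$ only if that vertex is spare.

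The edges of a link $L\in\mathcal T_2$ split alternately into two matchings, one of which may be empty.
Both matchings cover every internal vertex of $L$, and each end of $L$ is covered by exactly one of them.
Choose one of the two matchings for each $L\in\mathcal T_2$.
Let $F$ be the spanning subgraph of $G$ whose edges are these matchings, the edges of the links of $\mathcal T_1$, and $E_0$.

\begin{claim}\label{clm:components}
However the matchings are chosen, the components of $F$ are a path from $u$ to $W$, a path from $v$ to $W$, some links, and some isolated vertices of $W$.
Each of the first two paths has exactly one vertex in $W$.
\end{claim}

\begin{subproof}
In $F$, the vertices $u$ and $v$ have degree one, the other vertices of $R$ have degree two, and the vertices of $W$ have degree at most one.
Each link of $\mathcal T_1$ is a component of $F$.
Every vertex $r\in R$ outside these links has $d(r)\ge1$, so $E_0$ joins it to a spare child.
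Descending repeatedly, we reach $W$.
Thus every component of $F$ meets $W$, and the claim follows from the degrees.
\end{subproof}

Call a vertex of $W$ a \emph{port} if it has degree one in $F$.
By Claim~\ref{clm:components} the number of ports is even, so an even number of hubs contain an odd number of ports.
Changing the matching of a link $L\in\mathcal T_2$ changes this parity at exactly the two hubs that $L$ joins.
In a tree, every even set of vertices is the set of odd-degree vertices of some set of edges.
Hence we can choose the matchings so that every hub contains an even number of ports.

Join the paths at $u$ and $v$ by a new edge $uv$, and regard the result as one more link.
Let $M$ be the multigraph on $[m]$ that has an edge, possibly a loop, for this link and for each link that is a component of $F$.
All degrees in $M$ are even and positive, and $M$ is connected because of $\mathcal T_1$.
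Take an Euler tour of $M$ and follow the corresponding links.
At each visit to a hub, the tour arrives at one port and leaves from another, and these two ports are adjacent.
At one visit to each hub, we also pass through all vertices of the hub that are not ports.
The result is a cycle through every vertex that uses the new edge $uv$.
Deleting that edge gives the required path.
\end{proof}

\section{Purifying the forest}\label{sec:purify}

A link may have to descend a long way through $\Phi$, so it can obstruct many other links.
To avoid this we choose only a short middle piece of each link, and postpone the choice of the rest.
This is safe when all the routes kept open from an end of the piece lead to hubs that are already connected to each other.

\subsection{The statement}

\begin{theorem}\label{thm:linking}
Let $G$ be $1008$-tough.
For every scaffold in $G$ and all distinct $u,v\in R$, there is a linking for $u,v$.
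\end{theorem}

We fix $G$, the scaffold, $u$ and $v$ for the rest of the section.

A \emph{cell} is either the set of the five children of a vertex of $R$, or a set consisting of one vertex that has no parent.
The cells partition $V(G)$.
By (S2), every hub contains at least nine cells of size one.

A \emph{support} of a vertex $x$ is a subtree of $\Phi$, formed by $x$ and some of its descendants, in which every vertex of $R$ has exactly three children.
Its \emph{base} is the nonempty set of all $i\in[m]$ such that the support meets $W_i$.
A vertex $x\in W_i$ has only one support, namely $\{x\}$, and its base is $\{i\}$.

\begin{definition}\label{def:connector}
A \emph{connector} consists of a path $Q$ of $G$ and a support of each end of $Q$, where $Q$ is either a single edge or a path $a\,r\,b$ such that $a$ and $b$ are children of $r$.
The connector \emph{uses} the cells that meet $Q$.
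It \emph{crosses} a partition if each of its two bases lies inside a class, and these two classes are different.
\end{definition}

A connector uses at most two cells, and $Q$ has at most two vertices in each of them.
The supports play no part in deciding which cells are used.

\subsection{Pure and mixed vertices}

The next lemma is the only place in this section where toughness is needed.

\begin{lemma}[Purification]\label{lem:purify}
Let $\cP$ be a partition of $[m]$ into $p\ge2$ classes, and let $Y$ be a set of at most $8(p-1)$ cells.
Then some connector crosses $\cP$ and uses no cell of $Y$.
\end{lemma}

\begin{proof}
Suppose not.
Call a vertex \emph{pure} if it has a support whose base lies inside a class of $\cP$, and \emph{mixed} otherwise.
For each pure vertex fix such a support, and \emph{label} the vertex with the corresponding class.
All vertices of $W$ are pure.
Let $Z\subseteq R$ be the set of mixed vertices.

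\begin{claim}\label{clm:mixed}
$|Z|\le9|Y|$.
\end{claim}

\begin{subproof}
Let $Z_1$ be the set of mixed vertices that have at least three pure children, and let $r\in Z_1$.
If three children of $r$ had the same label, their supports would combine into a support showing that $r$ is pure.
So $r$ has pure children $a,b$ with different labels, and $a\,r\,b$ is the path of a connector that crosses $\cP$.
Hence $Y$ contains the cell of $r$ or the cell formed by the children of $r$.
One cell accounts for at most five vertices $r$ in the first way and at most one in the second, so $|Z_1|\le6|Y|$.

Every vertex of $Z\setminus Z_1$ has at least three mixed children, and distinct vertices have disjoint sets of children.
Thus $3|Z\setminus Z_1|\le|Z|$, which gives $|Z|\le\frac32|Z_1|\le9|Y|$.
\end{subproof}

Let $X$ be the union of $Z$ and the cells in $Y$.
Then $|X|\le14|Y|\le112(p-1)$.
Every vertex of $G-X$ is pure.
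Adjacent vertices of $G-X$ have the same label, since otherwise the edge between them would give a connector that crosses $\cP$ and uses no cell of $Y$.
So $G-X$ has at least as many components as it has labels.

Each class contains the index of a hub, and that hub contains nine cells of size one.
The class occurs as a label in $G-X$ unless all nine belong to $Y$.
Therefore
\[
\comp(G-X)\ge p-\frac{|Y|}9\ge\frac{p+8}9>1 .
\]
As $G$ is $1008$-tough, $|X|\ge112(p+8)$, a contradiction.
\end{proof}

\subsection{Sound sets}

We build both trees of links together.
From now on every connector also carries a \emph{type} $\sigma\in\{1,2\}$, and we regard its bases as subsets of $[m]\times\{\sigma\}$.
Put $\Omega=[m]\times\{1,2\}$.

For a set $B$ of connectors, let $\cP(B)$ be the finest partition of $\Omega$ in which, for each member of $B$, the union of its two bases lies inside one class.
No class of $\cP(B)$ meets both copies of $[m]$.
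An ordering $e_1,\dots,e_k$ of $B$ is \emph{sound} if every $e_i$ crosses $\cP(\{e_1,\dots,e_{i-1}\})$, and $B$ is \emph{sound} if it has such an ordering.
Adding a crossing connector merges exactly two classes.
So for a sound set $B$, the partition $\cP(B)$ has $2m-|B|$ classes, and $|B|\le2m-2$.

A subset of a sound set need not be sound, but the following exchange property holds.

\begin{lemma}\label{lem:exchange}
Let $j\ge1$ and let $B_0\supseteq B_1\supseteq\dots\supseteq B_j$ be sound sets.
Let $x\notin B_0$ be a connector that crosses $\cP(B_j)$ but not $\cP(B_{j-1})$.
Then there is $b\in B_{j-1}\setminus B_j$ such that, for every $i<j$, the set $B_i+x-b$ is sound and $\cP(B_i+x-b)=\cP(B_i)$.
\end{lemma}

\begin{proof}
We first show how to extend a sound ordering.

\begin{claim}\label{clm:extend}
Let $A$ and $B$ be sound, and suppose that $\cP(A)$ refines $\cP(B)$.
Then any sound ordering of $A$ can be continued by members of $B$ to a sound ordering of a set $A'$ with $\cP(A')=\cP(B)$.
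In particular $|A'|=|B|$.
\end{claim}

\begin{subproof}
Go through a sound ordering $e_1,e_2,\dots$ of $B$, and append $e_i$ whenever it crosses the current partition.
The current partition always refines $\cP(B)$.
We check by induction that, once $e_i$ has been considered, it is refined by $\cP(\{e_1,\dots,e_i\})$.
When $e_i$ is reached, the induction hypothesis shows that each base of $e_i$ lies inside a current class.
Either the two classes coincide, or we append $e_i$ and merge them.
At the end the current partition is $\cP(B)$.
\end{subproof}

The set $B_j+x$ is sound.
Each base of $x$ lies inside a class of $\cP(B_j)$, and hence inside a class of $\cP(B_{j-1})$.
Since $x$ does not cross $\cP(B_{j-1})$, the latter two classes coincide.
So $\cP(B_j+x)$ refines $\cP(B_{j-1})$.
Claim~\ref{clm:extend} gives a sound set $A'$ with $B_j+x\subseteq A'\subseteq B_{j-1}+x$, $\cP(A')=\cP(B_{j-1})$ and $|A'|=|B_{j-1}|$.
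Thus $A'=B_{j-1}+x-b$ for some $b\in B_{j-1}\setminus B_j$.

Now let $i<j$.
By Claim~\ref{clm:extend}, $B_i$ has a sound ordering that begins with $B_{j-1}$.
Replace this initial segment by a sound ordering of $A'$.
The partition at the end of the segment is unchanged, and so are all later partitions.
This gives the required ordering of $B_i+x-b$.
\end{proof}

\subsection{Choosing the connectors}

A connector is \emph{admissible} if it uses neither the cell of $u$ nor the cell of $v$.
Two connectors \emph{clash} if they use a common cell; in particular, a connector clashes with itself.

\begin{lemma}\label{lem:select}
There is a sound set of $2m-2$ admissible connectors, no two of which clash.
\end{lemma}

\begin{proof}
A \emph{tower} is a sequence $(B_0,x_1,B_1,\dots,x_k,B_k)$, with $k\ge0$, in which the $x_i$ are admissible connectors, the $B_i$ are sound sets of admissible connectors, and the following hold.
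\begin{itemize}
\item[(T1)] $B_0\supseteq B_1\supseteq\dots\supseteq B_k$, and every inclusion except possibly the last is strict. No two members of $B_0$ clash.
\item[(T2)] Each $x_i$ crosses $\cP(B_{i-1})$, and $x_i$ does not clash with $x_{i'}$ for $i\ne i'$.
\item[(T3)] Every member of $B_0$ that clashes with $x_i$ belongs to $B_{i-1}\setminus B_i$.
\end{itemize}
Its \emph{signature} is $(|B_0|,\dots,|B_k|)$.
Order signatures lexicographically, counting a sequence as larger than its proper initial segments.
There are finitely many signatures, and $(\emptyset)$ is a tower.
Choose a tower with the largest signature, and suppose for a contradiction that $|B_0|\le2m-3$.

\begin{claim}\label{clm:last}
$k\ge1$ and $B_k=B_{k-1}$.
\end{claim}

\begin{subproof}
Otherwise all inclusions in (T1) are strict, so $k\le D$, where $D=|B_0\setminus B_k|$.
Let $Y$ consist of the cells of $u$ and $v$ and all cells used by $x_1,\dots,x_k$ or by members of $B_0\setminus B_k$.
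Then $|Y|\le2+2k+2D\le4D+2$.

The partition $\cP(B_k)$ has $2m-|B_k|\ge D+3$ classes.
So one copy of $[m]$ is divided into $p\ge(D+3)/2$ classes.
Then $p\ge2$ and $|Y|\le8(p-1)$.
By Lemma~\ref{lem:purify}, some connector $x$ of the corresponding type crosses $\cP(B_k)$ and uses no cell of $Y$.
It is admissible, it clashes with none of $x_1,\dots,x_k$, and every member of $B_0$ that clashes with it lies in $B_k$.
Appending $x_{k+1}=x$ and $B_{k+1}=\emptyset$ gives a tower with a larger signature, a contradiction.
\end{subproof}

Put $x=x_k$.
By Claim~\ref{clm:last} and (T3), $x$ clashes with no member of $B_0$, and so $x\notin B_0$.
Let $j$ be least such that $x$ crosses $\cP(B_j)$.
By (T2), $j\le k-1$.
If $j=0$, then $(B_0+x)$ is a tower with a larger signature.
So $j\ge1$.
Take $b$ from Lemma~\ref{lem:exchange}, and put
\[
B_i'=B_i+x-b\quad(0\le i<j),\qquad B_j'=B_j+x .
\]
These sets are sound and nested.
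We have $B'_{i-1}\setminus B'_i=B_{i-1}\setminus B_i$ for $1\le i<j$, and $B'_{j-1}\setminus B'_j=(B_{j-1}\setminus B_j)-b$.

We check that $(B'_0,x_1,B'_1,\dots,x_j,B'_j)$ is a tower.
Condition (T1) holds because $x$ clashes with no member of $B_0$.
Condition (T2) holds because $\cP(B'_i)=\cP(B_i)$ for $i<j$.
Condition (T3) holds because $b\notin B'_0$, and $x$ clashes with none of $x_1,\dots,x_j$.
The new signature agrees with the old one before position $j$ and is larger at position $j$.
This contradiction shows that $|B_0|=2m-2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linking}}

\begin{proof}
Let $B$ be given by Lemma~\ref{lem:select}.
Call a vertex \emph{occupied} if it is $u$ or $v$ or lies on the path of a member of $B$.
The members of $B$ are admissible and no two clash, so their paths are disjoint and avoid $u$ and $v$.
For the same reason, every cell contains at most two occupied vertices.

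For each end $x$ of the path of each member of $B$, we build a \emph{chain} inside the support of $x$.
Start at $x$, and as long as the current vertex is in $R$, move to an unoccupied child in the support.
There is such a child, because the support offers three children and they lie in one cell.
The chain ends in a hub whose index is in the base of the support.

If a chain contains a vertex $y$ other than its start, then $y$ is unoccupied and the start is the nearest occupied ancestor of $y$.
It follows that the chains are pairwise disjoint, and that each chain has its start as its only occupied vertex.
So the path of each $e\in B$ and its two chains form a link $L_e$, and these links satisfy (L1).

Regard $L_e$ as an edge on $\Omega$, in the copy of $[m]$ given by the type of $e$.
This edge has one end in each base of $e$.
Add these edges in a sound ordering of $B$.
By induction, each edge joins two different components, and after each step the components are the classes of the current partition.
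At the end there are two classes, namely the two copies of $[m]$.
Hence the links of each type form a tree of links.

Finally, let $r\in R$.
At most two children of $r$ are occupied.
An unoccupied child that lies on a link follows $r$ on a chain, and $r$ lies on at most one chain.
So at least two of the five children of $r$ are spare, which is (L2).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $G$ is not complete.
Let $u$ and $v$ be distinct vertices.
As $h(G)\ge1$, the graph $G$ is both $183h(G)$-tough and $1008$-tough.
Lemma~\ref{lem:scaffold} gives a scaffold with $u,v\in R$, and Theorem~\ref{thm:linking} gives a linking for $u,v$.
By Lemma~\ref{lem:complete}, there is a Hamilton path with ends $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be as in the theorem, and put $n=|G|$.
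We may assume that $G$ is not complete.
Since $t^8-(t-1)^8\ge t^7$, we have
\begin{equation}\label{eq:slack}
200t^8-t\ge200(t-1)^8+1000 .
\end{equation}
By Lemma~\ref{lem:paths}(1) and Theorem~\ref{thm:general}, $G$ is Hamiltonian-connected.

By Lemma~\ref{lem:paths}(2), there are a vertex $w$ and a path $p_1p_2\cdots p_t$ in $G[N(w)]$.
The cycles $wp_1\cdots p_jw$ with $2\le j\le t$ have all lengths from $3$ to $t+1$.
Let $G'=G-\{w,p_2,\dots,p_{t-1}\}$.
By Lemma~\ref{lem:tough}, $G'$ is $(200t^8-t)$-tough.
By \eqref{eq:slack}, Lemma~\ref{lem:paths}(1) and Theorem~\ref{thm:general}, it has a Hamilton path $Q_0$ from $p_1$ to $p_t$, and $|Q_0|=n-t+1$.

If a path in $G'$ has at least $t$ vertices, then its first $t$ vertices span a chord.
Using this chord keeps the ends of the path and removes between $1$ and $t-2$ vertices.
So there are paths $Q_0,Q_1,\dots,Q_k$ from $p_1$ to $p_t$ in $G'$ with $1\le|Q_{i-1}|-|Q_i|\le t-2$ for all $i\in[k]$, and with $|Q_k|\le t-1$.

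For $1\le j\le t-1$, the path $p_1\cdots p_j\,w\,p_t$ has $j$ internal vertices, none of them in $G'$.
Together with $Q_i$ it forms a cycle of length $|Q_i|+j$.
These lengths include every integer from $t$ to $n$, so $G$ is pancyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
If every component of $H$ is a path, then $H$ is an induced subgraph of $P_t$ for some $t\ge3$, and Theorem~\ref{thm:main} applies.

Suppose instead that some component of $H$ is not a path, and let $\tau\ge1$.
By Theorem~\ref{thm:alon}, there is a $d$-regular $\tau$-tough graph $F$, with $d\ge2$, whose girth exceeds $\max\{|H|,d+1\}$.
If $H$ contains a cycle, then $F$ is $H$-free, and it is not pancyclic because it has no triangle.

Otherwise $H$ is a forest with a vertex of degree at least three, so it contains an induced claw.
The line graph $G$ of $F$ is claw-free, and hence $H$-free.
Since $F$ is $\tau$-tough and not complete, every vertex cut of $F$, and hence every edge cut, has size at least $2\tau$.
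Suppose that $G-X$ has $q\ge2$ components.
They correspond to $q$ components of the graph obtained from $F$ by deleting the edges in $X$, and at least $2\tau$ edges of $X$ leave each of these.
Each edge is counted at most twice, so $|X|\ge\tau q$.
Thus $G$ is $\tau$-tough.

Any $d+1$ edges of $F$ form a forest, and every block of the line graph of this forest is a clique of size at most $d$.
So $G$ has no cycle of length $d+1$, although $|G|>d+1\ge3$.
Hence $G$ is not pancyclic.
\end{proof}

\end{document}
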